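\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Periodic capillary Whitham and fractional KdV equations]{Global regularity for the periodic capillary Whitham\\ and fractional KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic solutions of the Burgers equation perturbed by a dispersive term of order $1+\alpha$. Global regularity on the circle is known for $\alpha\ge1$. We prove that, for $\frac{10}{21}<\alpha<1$, a solution remains regular as long as its energy norm remains bounded. This range contains the mass-critical index $\alpha=\frac12$. In particular, periodic solutions of the capillary Whitham equation are global whenever their mass is smaller than that of the ground state. We also obtain global solutions for data of small energy norm in the mass-supercritical range $\frac{10}{21}<\alpha<\frac12$, and for all data when $\alpha>\frac12$. In each case the higher Sobolev norms grow at most polynomially.
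\end{abstract}

\maketitle

\section{Introduction}

This article establishes global regularity for periodic solutions of the fractional Korteweg--de Vries equation
\[
u_t+\partial_x(u^2)=\partial_x|D|^\alpha u
\]
at and slightly below the mass-critical index $\alpha=\frac12$, as well as above it. The family interpolates between the Burgers ($\alpha=0$), Benjamin--Ono ($\alpha=1$) and KdV ($\alpha=2$) equations, and is a standard model for the competition between a quadratic nonlinearity and weak dispersion~\cite{LPS,KS}. The index $\alpha=\frac12$ corresponds to capillary water waves, and it is the order of the Whitham equation with surface tension.

Klein and Saut~\cite{KS} conjectured that smooth solutions on the line are global if $\frac12<\alpha<1$, and that blowup can occur if $\alpha\le\frac12$. They also asked whether weak dispersion is enough to make small solutions global. On the line, Molinet, Pilod and Vento~\cite{MPV} proved global well-posedness for $\alpha>\frac67$. On the circle, where solutions do not decay and there is no local smoothing, global well-posedness is known for $\alpha\ge1$; see~\cite{Mol,MV,Sch}. For $0<\alpha<1$, J\"ockel~\cite{Joc} proved local well-posedness in $H^s(\TT)$ with $s>\frac32-\alpha$, which does not reach the energy space $H^{\alpha/2}$. We are not aware of any published global regularity theorem on the circle in this range, even for small data.

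We show in Theorem~\ref{thm:main} that, for $\frac{10}{21}<\alpha<1$, the $H^{\alpha/2}$ norm controls the higher norms. The main difficulty is that this norm does not even bound $\norm{u}_{L^\infty}$. We prove that solutions nevertheless satisfy bilinear space-time estimates with no loss of derivatives. These estimates control the quintic terms that are left in the $H^s$ energy identity after two normal form corrections.

\subsection*{Methods} The hierarchy of corrected energies is that of Colliander, Keel, Staffilani, Takaoka and Tao~\cite{CKSTT}. Bilinear estimates were derived from interaction identities by Planchon and Vega~\cite{PV}. We follow the scheme of Ifrim and Tataru~\cite{IT2,IT3}, who apply such identities to frequency-localized, corrected densities of a solution and its translates, using Tao's frequency envelopes~\cite{Tao}. A periodic identity of the same div-curl type was used by Wang and Zhou~\cite{WZ}. Normal forms that leave the low-frequency transport in the equation were used for Benjamin--Ono type equations in~\cite{IT1,AL}.

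\subsection*{Weaker dispersion} The number $\frac{10}{21}$ comes from our quintic estimates, and we do not expect it to be optimal. The energy is subcritical for all $\alpha>\frac13$, but we cannot treat $\frac13<\alpha\le\frac{10}{21}$. Nor do we prove blowup above the mass threshold when $\alpha=\frac12$.

\subsection*{Periodic travelling waves} Orbital stability of periodic waves has been studied for $\alpha>\frac13$; see~\cite{HJ,NLP}. For $\alpha<1$, the conclusions depend on the perturbed solutions existing globally. Orbital stability gives a bound in $H^{\alpha/2}$ on the interval of existence, so Theorem~\ref{thm:main} supplies global existence for $H^2$ perturbations when $\alpha>\frac{10}{21}$.

\section{Weakly dispersive equations on the circle}

Let $\TT=\RR/2\pi\ZZ$, $D=-i\partial_x$ and $f^y=f(\cdot+y)$. Throughout,
\[
\tfrac{10}{21}<\alpha<1,\qquad \kappa=\alpha-\tfrac{10}{21},\qquad \omega(\xi)=\xi|\xi|^\alpha .
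\]
We fix a bounded odd sequence $r\colon\ZZ\to\RR$, put $R=ir(D)$, and consider real solutions of
\begin{equation}\label{eq:main}
u_t+\partial_x(u^2)=i\omega(D)u+Ru,\qquad u(0)=u_0 .
\end{equation}

\begin{example}\label{ex:whitham}
The capillary Whitham equation with surface tension $\beta>0$ is
\[
h_t+\partial_x(h^2)+p_\beta(D)h_x=0,\qquad p_\beta(\xi)=\Big(\frac{(1+\beta\xi^2)\tanh\xi}{\xi}\Big)^{1/2}.
\]
The substitution $h(t,x)=-\sqrt\beta\,u(\sqrt\beta\,t,-x)$ turns it into~\eqref{eq:main} with $\alpha=\frac12$ and $r(k)=O(|k|^{-1/2})$.
\end{example}

We use the classical local theory~\cite{Kato,ABFS}, which only requires the linear part to be a skew-adjoint Fourier multiplier. For $s>\frac32$ and $u_0\in H^s(\TT)$ there is a unique maximal solution $u\in C([0,T^*);H^s)$. It depends continuously on $u_0$, and $T^*<\infty$ implies $\int_0^{T^*}\norm{u_x}_{L^\infty}dt=\infty$. In particular $T^*$ does not depend on $s$. The mean $\langle u\rangle$, the norm $\norm{u}_{L^2}$ and the Hamiltonian
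\[
\pi\sum_{k\ne0}\Big(|k|^\alpha+\frac{r(k)}k\Big)|\hat u(k)|^2-\frac13\int_\TT u^3\,dx
\]
are conserved. Replacing $u$ by $u(t,x+2\langle u_0\rangle t)-\langle u_0\rangle$, we may assume in all proofs that the mean is zero.

Let $Q$ be the ground state of $|D|^{1/2}Q+Q=Q^2$ on $\RR$. It gives the sharp Gagliardo--Nirenberg inequality (see~\cite{FL})
\begin{equation}\label{eq:GN}
\norm{f}_{L^3(\RR)}^3\le\frac{3\norm{f}_{L^2(\RR)}}{2\norm{Q}_{L^2(\RR)}}\,\norm{|D|^{1/4}f}^2_{L^2(\RR)} .
\end{equation}

\begin{lemma}\label{lem:energy}
The norm $\norm{u(t)}_{H^{\alpha/2}}$ is bounded on $[0,T^*)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\alpha=\frac12$ and $\norm{u_0-\langle u_0\rangle}_{L^2(\TT)}<\norm{Q}_{L^2(\RR)}$;
\item[(ii)] $\alpha<\frac12$ and $\norm{u_0-\langle u_0\rangle}_{H^{\alpha/2}}$ is small enough, depending on $\alpha$ and $r$;
\item[(iii)] $\alpha>\frac12$.
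\end{enumerate}
\end{lemma}

\begin{proof}
The term containing $r$ in the Hamiltonian is $O(\norm{u}_{L^2}^2)$, and $\norm{u}_{L^3}^3\lesssim\norm{u}_{L^2}^{3-1/\alpha}\norm{u}_{H^{\alpha/2}}^{1/\alpha}$. This gives (iii) directly and (ii) by a continuity argument. For (i), apply~\eqref{eq:GN} to $f=\mathbf 1_{[0,2\pi]}u^y$ and average over $y\in\TT$. The cross terms between different Fourier modes of $u$ disappear. Since $\mathbf 1_{[0,2\pi]}\in H^{1/4}(\RR)$ and $|\xi|^{1/2}\le|k|^{1/2}+|\xi-k|^{1/2}$, we get
\[
\norm{u}_{L^3(\TT)}^3\le\frac{3\norm{u}_{L^2(\TT)}}{2\norm{Q}_{L^2(\RR)}}\Big(\norm{|D|^{1/4}u}_{L^2(\TT)}^2+C\norm{u}_{L^2(\TT)}^2\Big).
\]
The conserved quantities therefore bound $\norm{u}_{H^{1/4}}$.
\end{proof}

\section{Multilinear Fourier multipliers}

A function $m$ on $\RR^n$ defines the operator
\[
m(f_1,\dots,f_n)=\sum_{k\in\ZZ^n}m(k)\hat f_1(k_1)\cdots\hat f_n(k_n)e^{i(k_1+\dots+k_n)x}.
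\]

\begin{definition}
The symbol $m$ has \emph{size} at most $C$ on a set $Z$ if, on $Z$, it equals $\int e^{iy\cdot\xi}d\nu(y)$ for a complex measure $\nu$ of total variation at most $C$.
\end{definition}

\begin{remark}\label{rem:translates}
If the product of the Fourier supports of the $f_j$ lies in $Z$, then $m(f_1,\dots,f_n)=\int f_1^{y_1}\cdots f_n^{y_n}\,d\nu(y)$. Hence any estimate for products that is uniform under translation of the factors also holds for $m$, up to the factor $C$. We use this without further comment.
\end{remark}

Our symbols contain terms such as $|\xi_1+\xi_2|^\alpha$, so they are not smooth. The following class allows for these terms and retains some H\"older regularity.

\begin{definition}
Let $W$ be the Banach algebra of functions $\int e^{iy\cdot\xi}d\nu(y)$ on $\RR^d$ with finite norm $\int(1+|y|)^{\alpha/2}d|\nu|(y)$. For $O\subset\RR^d$ open, $\cW(O)$ is the algebra of functions that agree, near each point of $O$, with an element of $W$.
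\end{definition}

The class $\cW$ contains the smooth functions and is stable under linear substitutions. If $m\in\cW(O)$ and $\zeta\in C_c^\infty(O)$, then $\zeta m\in W$.

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item[(a)] A real-analytic function of finitely many real elements of $\cW(O)$ belongs to $\cW(O)$. In particular, nonvanishing real elements are invertible.
\item[(b)] If $m\in\cW(\RR^d\setminus\{0\})$ is positively homogeneous of degree $\mu>\frac\alpha2$, then $m\in\cW(\RR^d)$.
\item[(c)] If $m\in\cW(O)$ and $Z\subset O$ is compact, then $m(\xi/H)$ has size $\lesssim1$ on $HZ$, uniformly in $H>0$. If moreover $O=\RR^d$ and $m=0$ when $\xi_1=\dots=\xi_l=0$, then it has size $\lesssim(K/H)^{\alpha/2}$ on the part of $HZ$ where $|\xi_1|,\dots,|\xi_l|\le2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) is the Wiener--L\'evy argument. For $\zeta\in C_c^\infty$ and $\delta\le1$ we have
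\[
\norm{(e^{iy\cdot\xi}-1)\zeta(\xi/\delta)}_W\lesssim|y|^{\alpha/2}\min(1,\delta|y|)^{1-\alpha/2}.
\]
By dominated convergence, $(m-m(\xi^*))\zeta((\cdot-\xi^*)/\delta)\to0$ in $W$ as $\delta\to0$. These functions can therefore be substituted into a convergent power series.

For (b), take a dyadic partition of unity and write $m=\sum_{j\ge0}2^{-j\mu}(\zeta m)(2^j\cdot)$ near the origin. The $j$-th term has norm $O(2^{j(\alpha/2-\mu)})$.

The first part of (c) is immediate. For the second, represent $m$ by a measure on a ball centred at $0$ that contains $Z$, and subtract $m(0,\dots,0,\xi_{l+1},\dots,\xi_d)$. With $\xi'=(\xi_1,\dots,\xi_l)$, the factor $e^{iy'\cdot\xi'/H}-1$ has size $\lesssim\min(1,|y|K/H)\le(|y|K/H)^{\alpha/2}$ on the set in question.
\end{proof}

\begin{example}
By (b), $|\xi|^\alpha$ and $\omega$ belong to $\cW(\RR)$. We write $f[p,q]=(f(p)-f(q))/(p-q)$ for divided differences. The function $\omega[p,q]$ is homogeneous of degree $\alpha$ and is analytic near the nonzero points of the diagonal, so it belongs to $\cW(\RR^2)$. For the same reason,
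\begin{equation}\label{eq:quotient}
\frac{\xi_j(|\xi_2|^\alpha-|\xi_1|^\alpha)}{\xi_1+\xi_2}\in\cW(\RR^2),\qquad j=1,2 .
\end{equation}
\end{example}

We now introduce the corrections to the $H^s$ norm. Let $\Gamma_n=\{\xi_1+\dots+\xi_n=0\}$ and $\Omega_n=\sum_j\omega(\xi_j)$. For a symmetric function $m$ on $\Gamma_n$, set
\[
\Lambda_n(m)=\int_\TT m(u,\dots,u)\,dx,\qquad
\delta m=-n\Sym\big[(\xi_n+\xi_{n+1})\,m(\xi_1,\dots,\xi_{n-1},\xi_n+\xi_{n+1})\big],
\]
where $\Sym$ is the average over all permutations. For smooth solutions of~\eqref{eq:main},
\begin{equation}\label{eq:Lambda}
\frac{d}{dt}\Lambda_n(m)=i\Lambda_n(\Omega_nm)+i\Lambda_{n+1}(\delta m)+n\int_\TT m(Ru,u,\dots,u)\,dx .
\end{equation}
Given an integer $s\ge2$, we define
\[
b_2=\xi_1^{2s},\qquad b_3=-\frac{\delta b_2}{\Omega_3},\qquad b_4=-\frac{\delta b_3}{\Omega_4},\qquad m_5=\delta b_4 .
\]
On $\Gamma_4$ we use the linear coordinates $\eta_j=\xi_1+\xi_j$, $j=2,3,4$.

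\begin{lemma}\label{lem:symbols}
\begin{enumerate}
\item[(a)] We have $\Omega_3=\xi_1\xi_2\xi_3\widetilde\Omega_3$ and $\Omega_4=\eta_2\eta_3\eta_4\widetilde\Omega_4$, where $\widetilde\Omega_n\in\cW(\Gamma_n\setminus\{0\})$ has no zeros.
\item[(b)] For $n=3,4$, $b_n$ extends to a real, even, symmetric element of $\cW(\Gamma_n)$, homogeneous of degree $2s-(n-2)\alpha$.
\item[(c)] The symbol $m_5\in\cW(\Gamma_5)$ is homogeneous of degree $2s+1-2\alpha$, and it vanishes when three of its variables vanish. For $\xi\in\Gamma_4$ near $(1,1,-1,-1)$,
\begin{equation}\label{eq:null5}
m_5(0,\xi)=(\xi_1+\xi_3)w_3(\xi)+(\xi_1+\xi_4)w_4(\xi),\qquad w_3,w_4\in\cW .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By strict superadditivity of $\omega$ on $(0,\infty)$, $\Omega_3\neq0$ if $\xi_1\xi_2\xi_3\ne0$. Near a nonzero point with $\xi_1=0$,
\begin{equation}\label{eq:Omega3}
\Omega_3=\xi_1\big(|\xi_1|^\alpha-\omega[\xi_2,\xi_1+\xi_2]\big),
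\end{equation}
and the second factor does not vanish. This proves the claim for $\Omega_3$.

If $\eta_2\ne0$, the even function $F(t)=\omega(\frac{\eta_2}2+t)+\omega(\frac{\eta_2}2-t)$ is strictly monotone in $|t|$. Since $\Omega_4=F(\frac{\xi_1-\xi_2}2)-F(\frac{\xi_3-\xi_4}2)$, the zero set of $\Omega_4$ is $\{\eta_2\eta_3\eta_4=0\}$. Up to permutation, its nonzero points are of three types:
\[
\text{(P1) } (x,-x,-z,z),\ xz\ne0,\ |x|\ne|z|;\qquad\text{(P2) } (0,0,-z,z);\qquad\text{(P3) } (x,x,-x,-x).
\]
Near (P1) and (P2) we write $\Omega_4=\eta_2(\omega[\xi_1,-\xi_2]-\omega[\xi_3,-\xi_4])$. The second factor is in $\cW$ and is nonzero. Near (P3), $\Omega_4$ is analytic and vanishes for $\eta_3\eta_4=0$, and $\partial_{\eta_3}\partial_{\eta_4}\Omega_4=\omega''(x)\ne0$ at the point. This proves (a).

(b) The polynomial $\delta b_2=\frac23\sum\xi_j^{2s+1}$ is divisible by $\xi_1\xi_2\xi_3$ on $\Gamma_3$. So the claim for $b_3$ follows from (a) and Lemma~\ref{lem:W}. By~\eqref{eq:Omega3}, near $\eta=0$ and $x\ne0$ we have
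\begin{equation}\label{eq:Phi}
b_3(\eta,x,-\eta-x)=\Phi(|\eta|^\alpha,\eta,x)
\end{equation}
with $\Phi$ analytic.

Grouping complementary pairs of indices gives $\delta b_3=-\frac12(T_2+T_3+T_4)$, where
\[
T_2=\eta_2\big[b_3(\eta_2,\xi_3,\xi_4)-b_3(\eta_2,-\xi_1,-\xi_2)\big]
\]
and $T_3,T_4$ are obtained by permuting the indices $2,3,4$. Each $T_j$ vanishes on $\{\eta_2\eta_3\eta_4=0\}$. By (a) and Lemma~\ref{lem:W}, it suffices to show that $\delta b_3$ is divisible in $\cW$ by $\eta_2$ near (P1) and (P2), and by $\eta_3\eta_4$ near (P3).

The term $T_2$ is always divisible by $\eta_2$. Near (P1), $T_3$ and $T_4$ are analytic, so they are divisible by $\eta_2$ as well.

Near (P2), put $x=\xi_4$. Then
\[
T_3+T_4=\Theta(|\xi_1|^\alpha,\xi_1,\xi_2,x)+\Theta(|\xi_2|^\alpha,\xi_2,\xi_1,x),
\]
where
\[
\Theta(\tau,\xi_1,\xi_2,x)=(x+\xi_2)\Phi(\tau,\xi_1,x+\xi_2)-(x+\xi_1)\Phi(\tau,\xi_1,x).
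\]
The function $\Theta$ is analytic and vanishes for $\xi_1=\xi_2=0$. By~\eqref{eq:quotient}, replacing $|\xi_2|^\alpha$ by $|\xi_1|^\alpha$ in the second term changes $T_3+T_4$ by an element of $\eta_2\cW$. The resulting expression is analytic in $(|\xi_1|^\alpha,\xi_1,\eta_2,x)$ and is zero when $\eta_2=0$. So it also lies in $\eta_2\cW$.

Near (P3), $T_2$ is analytic and hence divisible by $\eta_3\eta_4$. By~\eqref{eq:Phi},
\[
T_3=\eta_3\big[\Phi(|\eta_3|^\alpha,\eta_3,\xi_4)-\Phi(|\eta_3|^\alpha,\eta_3,-\xi_1)\big]\in\eta_3\eta_4\cW,
\]
and $T_4$ is treated in the same way. This proves (b).

(c) The symbol $m_5$ is odd and symmetric, so $m_5(0,0,0,x,-x)=0$. In $m_5(0,\xi)$, the four terms in which $0$ is added to one of the $\xi_j$ sum to a multiple of $b_4(\xi)\sum\xi_j=0$. The other six form a multiple of $T_2+T_3+T_4$, with $b_3$ replaced by $b_4(0,\cdot)$. The new $T_3$ and $T_4$ carry the factors $\eta_3$ and $\eta_4$. The function $b_4(0,\cdot)$ is analytic near $(2,-1,-1)$, by its definition as a quotient. Thus the new $T_2$ is analytic near $(1,1,-1,-1)$, and it vanishes for $\eta_3=0$. This gives~\eqref{eq:null5}.
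\end{proof}

\section{Global well-posedness}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\frac{10}{21}<\alpha<1$ and $s\ge2$, and let $u\in C([0,T^*);H^s(\TT))$ be a maximal solution of~\eqref{eq:main}. If
\[
E:=\sup_{0\le t<T^*}\norm{u(t)}_{H^{\alpha/2}}<\infty,
\]
then $T^*=\infty$. If $s$ is an integer, then moreover
\begin{equation}\label{eq:growth}
\norm{u(t)}_{H^s}\le C\Big(\norm{u_0}_{H^s}+(1+t)^{(s-\alpha/2)/\kappa}\Big),\qquad C=C(\alpha,r,s,E).
\end{equation}
In particular, in each of the three cases of Lemma~\ref{lem:energy} the solution is global, and it is smooth if $u_0$ is smooth.
\end{theorem}

\begin{remark}
By Example~\ref{ex:whitham}, the capillary Whitham equation has a global solution for every $h_0\in H^s(\TT)$, $s\ge 2$, with
\[
\norm{h_0-\langle h_0\rangle}_{L^2}<\sqrt\beta\,\norm{Q}_{L^2(\RR)}.
\]
The same threshold applies to any other period, because the rescaling to period $2\pi$ preserves the $L^2$ norm and leaves $r$ bounded. Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$.
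\end{remark}

The proof requires three lemmas, for which we fix some notation. Let $s\ge2$ be an integer, and let $u$ be a smooth solution of mean zero on $[0,T]$ with $\norm{u(t)}_{H^{\alpha/2}}\le E$. Let $I\subset[0,T]$ be an interval of length at most one, and write $\norm{\cdot}_p$ for the norm of $L^p(I\times\TT)$.

Let $\lambda=1+\eps$, where $\eps\le10^{-4}$ is a small constant that depends only on $\alpha$ and $s$, and put $\cN=\{\lambda^j:j\ge0\}$. Choose a smooth real function $\chi$ supported in $[\lambda^{-1},\lambda]$ with $\sum_{j\in\ZZ}\chi(\lambda^{-j}\xi)=1$ for $\xi>0$. For $K\in\pm\cN$ set $u_K=\chi(D/K)u$. Then $u=\sum_Ku_K$ and $u_{-K}=\overline{u_K}$. The \emph{box} of $(K_1,\dots,K_n)$ is the support of $\prod\chi(\xi_j/K_j)$. Two frequencies are \emph{close} if their moduli differ by a factor of at most $\lambda^2$, and \emph{separated} otherwise. We set
\[
A=1+\sup_{[0,T]}\norm{u(t)}_{H^s},\qquad c_K=\min\big(|K|^{-\alpha/2},A|K|^{-s}\big).
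\]
Implicit constants may depend on $\alpha,r,s,E$ and $\eps$, but not on $A$, $T$ or $I$. We have
\begin{equation}\label{eq:envelope}
\norm{u_K}_{L^\infty_tL^2_x}\lesssim c_K,\qquad\norm{u_K}_\infty\lesssim|K|^{1/2}c_K,\qquad c_H\lesssim(N/H)^{\alpha/2}c_N\quad\text{for }H\gtrsim N .
\end{equation}
The quantity to be controlled is
\[
X=1+\sup_{M\le N}Y_{N,M},\qquad Y_{N,M}=\sup_y\frac{\norm{D(u_N\overline{u_M^y})}_2}{Nc_Nc_M}\qquad(M,N\in\cN).
\]
It is finite because $u$ is smooth.

We call a tuple $(K_1,\dots,K_n)$ \emph{balanced} if $|K_1|\le\dots\le|K_n|=H$ and $|\sum K_j|\le100\eps H$. For $n\le5$ this implies $|K_{n-1}|\sim H$.

\begin{lemma}\label{lem:products}
The following estimates hold, also after arbitrary translations of the factors.
\begin{enumerate}
\item[(a)] If $|K_1|\le|K_2|$, then $\norm{u_{K_1}u_{K_2}}_2\lesssim X|K_1|^{1/3}c_{K_1}c_{K_2}$. The factor $|K_1|^{1/3}$ can be omitted if $K_1,K_2$ are separated.
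\item[(b)] If $|K_1|\le|K_2|$ and $K_3$ is arbitrary, then
\[
\norm{u_{K_1}u_{K_2}u_{K_3}}_2\lesssim X|K_1|^{5/21}|K_2|^{3/7}c_{K_1}c_{K_2}c_{K_3}.
\]
\item[(c)] For a balanced quadruple, at least one of the following holds:
\begin{enumerate}
\item[(c1)] $\norm{\prod u_{K_j}}_1\lesssim X^2\prod c_{K_j}$;
\item[(c2)] all $|K_j|\sim H$, and $\norm{\prod u_{K_j}}_1\lesssim X^2H^{1/3}c_H^4$;
\item[(c3)] the $K_j$ are pairwise close, with two of each sign.
\end{enumerate}
\item[(d)] For a balanced quintuple, at least one of the following holds:
\begin{enumerate}
\item[(d1)] $\norm{\prod u_{K_j}}_1\lesssim X^2H^{4/21}|K_3|^{-\alpha/2}c_H^2$;
\item[(d2)] $\norm{\prod u_{K_j}}_1\lesssim X^2H^{4/21}|K_1|^{-\alpha/2}c_H^2$, and $K_2,\dots,K_5$ are pairwise close, with two of each sign.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
The signs of the $K_j$ do not affect the norms. If $M\le N$ are separated, the frequencies of $u_N\overline{u_M^y}$ are $\gtrsim N$, which gives (a) in that case. For $\rho=|u_N|^2$, the Gagliardo--Nirenberg inequalities
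\[
\norm{\rho}_{L^2}\lesssim\norm{\rho_x}_{L^2}^{1/3}\norm{\rho}_{L^1}^{2/3}+\norm{\rho}_{L^1},\qquad
\norm{\rho}_{L^3}\lesssim\norm{\rho_x}_{L^2}^{4/9}\norm{\rho}_{L^1}^{5/9}+\norm{\rho}_{L^1}
\]
and H\"older's inequality in time give
\begin{equation}\label{eq:L46}
\norm{u_N}_4^2\lesssim XN^{1/3}c_N^2,\qquad\norm{u_N}_6^3\lesssim XN^{2/3}c_N^3 .
\end{equation}
The first bound completes (a).

In (b) we omit the common factor $X\prod c_{K_j}$. If $K_2,K_3$ are separated, we put $u_{K_1}$ in $L^\infty$ and get the bound $|K_1|^{1/2}$, which suffices. If $K_1$ and $K_3$ are both close to $K_2$, we use the $L^6$ bound and $\frac5{21}+\frac37=\frac23$. In the remaining case, $K_3$ is close to $K_2$ and $K_1$ is separated from it. Putting $u_{K_1}$ or $u_{K_3}$ in $L^\infty$ gives the bounds $|K_1|^{1/2}|K_2|^{1/3}$ and $|K_2|^{1/2}$. Their geometric mean with weights $\frac{10}{21},\frac{11}{21}$ is $|K_1|^{5/21}|K_2|^{53/126}$, and $\frac{53}{126}<\frac37$.

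For (c), if the pairs $(K_1,K_3)$ and $(K_2,K_4)$ are both separated, then (c1) holds. Otherwise three of the frequencies are pairwise close. The modulus of their sum is then comparable to each of them, so balance forces all $|K_j|\sim H$. If some pair is separated, (a) gives (c2). If not, balance gives (c3).

For (d), suppose first that $(K_2,K_4)$ and $(K_3,K_5)$ are both separated. We put $u_{K_1}$ in $L^\infty$ and obtain (d1), because $|K_1|^{1/2}c_{K_1}c_{K_2}\le H^{1/42}$. Otherwise $|K_2|\sim H$, by the same reasoning as before. If two of $K_2,\dots,K_5$ are separated, we apply (a) to them and (b) to the other three frequencies. This gives $X^2H^{3/7-\alpha}c_H^2$, which implies (d1) since $\frac\alpha2>\frac5{21}$. Finally, suppose that $K_2,\dots,K_5$ are pairwise close. Balance forces two of them to have each sign, and $K_1$ to be separated from $K_2$. Then (a) and~\eqref{eq:L46} give $X^2H^{2/3}c_{K_1}c_H^4$, which implies (d2).
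\end{proof}

Next we correct $u_N$ so that it nearly solves a linear equation. Fix a smooth, real, even function $\psi$ supported in $[-\eps,\eps]$ with $\psi(0)=1$, and put
\[
U_N=\psi(D/N)u,\qquad\mathcal T_N=2U_N\partial_x+(\partial_xU_N),\qquad L_N=\partial_t-i\omega(D)+\mathcal T_N .
\]
By~\eqref{eq:envelope}, $\norm{U_N}_\infty\lesssim N^{(1-\alpha)/2}$. Below, each of $a,a'$ is one of the functions $\chi(\xi)$, $\xi\chi(\xi)$.

\begin{lemma}\label{lem:normalform}
For $N\in\cN$, $N\ge10$, there are functions $v_{N,a}=a(D/N)u+B_{N,a}$, with frequencies in $[(1-2\eps)N,(1+2\eps)N]$, such that for $10\le M\le N$ and all $y$:
\begin{enumerate}
\item[(a)] $\norm{v_{N,a}}_{L^\infty_tL^2_x}\lesssim c_N$;
\item[(b)] $\norm{v_{N,a}\overline{v_{M,a'}^y}-a(D/N)u\cdot\overline{a'(D/M)u^y}}_2\lesssim XM^{-\kappa}c_Nc_M$;
\item[(c)] $\norm{(|U_N|+|U_M^y|)\,v_{N,a}v_{M,a'}^y}_2\lesssim XN^{\alpha-\kappa}c_Nc_M$;
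\item[(d)] $\norm{\re(L_Nv_{N,a}\cdot\overline{v_{N,a'}})}_1\lesssim X^2N^{\alpha-\kappa}c_N^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $L_Na(D/N)u=-iq_N(u,u)+a(D/N)Ru$, where $q_N(\xi)=Nq(\xi/N)$ and
\[
q(\xi_1,\xi_2)=(\xi_1+\xi_2)a(\xi_1+\xi_2)-\Sym\big[\psi(\xi_1)(\xi_1+2\xi_2)a(\xi_2)\big].
\]
The smooth function $q$ is supported in $|\xi_1+\xi_2-1|\le2\eps$ and vanishes on both axes. By Lemma~\ref{lem:symbols}(a),
\[
p(\xi_1,\xi_2)=\frac{q(\xi_1,\xi_2)}{\Omega_3(\xi_1,\xi_2,-\xi_1-\xi_2)}
\]
belongs to $\cW(\RR^2)$. For $\max|\xi_j|\ge2$ it equals $-a(\xi_1+\xi_2)/(\xi_1\xi_2\widetilde\Omega_3)$, and $|\xi_1|\sim|\xi_2|$ on this part of its support. Hence $p_N(\xi)=N^{-\alpha}p(\xi/N)$ has size $\lesssim H^{-\alpha}$ where $\max|\xi_j|\sim H$, and it vanishes there unless $H\gtrsim N$. We define
\[
B_{N,a}=p_N(Su,Su),\qquad S=\sum_{|K|\le N^2}\chi(D/K),
\]
and abbreviate it to $B_N$.

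Expand $B_N$ over boxes. Since $\sum_K|K|^{5/21}c_K\lesssim1$, \eqref{eq:envelope} and Lemma~\ref{lem:products}(a),(b) give
\begin{equation}\label{eq:B}
\norm{B_N}_{L^\infty_tL^2_x}\lesssim N^{\frac{1-3\alpha}2}c_N,\qquad
\norm{B_N}_2\lesssim XN^{\frac2{21}-\alpha}c_N,\qquad
\norm{B_Nu_K^y}_2\lesssim XN^{\frac37-\alpha}c_Nc_K
\end{equation}
for every $K$. The first bound gives (a). With Bernstein's inequality, the first two give
\[
\norm{B_NB_M^y}_2\le\norm{B_N}_2\norm{B_M}_\infty\lesssim XM^{\frac{23}{21}-\frac{5\alpha}2}c_Nc_M .
\]
Together with the third bound, this proves (b). In (c), the part without $B_N,B_M$ is $O(XN^{3/7}c_Nc_M)$ by Lemma~\ref{lem:products}(b). The rest is $O(XN^{(1-\alpha)/2}c_Nc_M)$ by (b). Both exponents are below $\alpha-\kappa=\frac{10}{21}$.

We turn to (d). By the choice of $p$, we have $L_Nv_{N,a}=F_1+F_2+F_3$, where
\begin{align*}
F_1&=a(D/N)Ru+2p_N(SRu,Su),\\
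F_2&=-iq_N(u,u)+iq_N(Su,Su),\\
F_3&=-2p_N(S\partial_x(u^2),Su)+\mathcal T_NB_{N,a}.
\end{align*}
As in the first bound of~\eqref{eq:B}, $\norm{F_1}_{L^\infty_tL^2_x}\lesssim c_N$, so $F_1$ contributes $O(c_N^2)$. In $F_2$ the symbol has size $\lesssim N$, and both inputs have modulus $\sim H\gtrsim N^2$ and are separated from $N$. By Lemma~\ref{lem:products}(a) and~\eqref{eq:B}, $F_2$ contributes at most
\[
XNc_N\sum_{H\gtrsim N^2}c_H^2\lesssim XN^{1-3\alpha/2}c_N^2 .
\]

The cubic term $F_3$ has frequencies within $3\eps N$ of $N$. We symmetrize its symbol and expand over boxes with $|K_1|\le|K_2|\le|K_3|=H$, where necessarily $H\ge N/4$. Summing the bounds for $p_N$ over dyadic shells shows that the symbol has size $\lesssim\min(H,N^2)^{1-\alpha}$. On boxes with $H\le2N$ the cutoff $S$ plays no role, and the symbol is $iN^{1-\alpha}\gamma(\xi/N)$, where
\[
\gamma=\Sym\big[-2(\xi_1+\xi_2)p(\xi_1+\xi_2,\xi_3)+\psi(\xi_3)(2\xi_1+2\xi_2+\xi_3)p(\xi_1,\xi_2)\big]\in\cW(\RR^3).
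\]
The function $\gamma$ is real, and direct substitution gives $\gamma(0,0,x)=0$.

The product $F_3\overline{B_{N,a'}}$ is a sum over quintuples, which are balanced after reordering. Let $H$ denote their largest modulus for the moment. Lemma~\ref{lem:products}(d) and~\eqref{eq:envelope} give
\[
\norm{F_3\overline{B_{N,a'}}}_1\lesssim X^2\sum_{H\gtrsim N}(\log H)^4N^{-\alpha}\min(H,N^2)^{1-\alpha}H^{\frac4{21}}c_H^2
\lesssim X^2(\log N)^5\big(1+N^{\frac{50}{21}-4\alpha}\big)c_N^2 .
\]
This is acceptable, since $\frac{50}{21}-4\alpha=\alpha-5\kappa$.

It remains to treat $\re(F_3\overline{a'(D/N)u})$. The quadruples $(K_1,K_2,K_3,-N)$ that occur are balanced after reordering. There are three cases.

\emph{Case 1: $|K_2|\le N/100$.} Then $H\le2N$. By Lemma~\ref{lem:W}(c), the symbol has size $\lesssim N^{1-\alpha}(|K_2|/N)^{\alpha/2}$. The pairs $(K_1,K_3)$ and $(K_2,N)$ are separated. The total contribution is therefore $O(X^2N^{1-3\alpha/2}(\log N)^2c_N^2)$.

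\emph{Case 2: $|K_2|>N/100$, and \textup{(c1)} or \textup{(c2)} holds.} Now $|K_2|\sim H$. The boxes of type (c1) contribute at most
\[
X^2\sum_{H\gtrsim N}\min(H,N^2)^{1-\alpha}N^{-\alpha/2}c_H^2\lesssim X^2(\log N)\big(N^{1-3\alpha/2}+N^{2-7\alpha/2}\big)c_N^2 .
\]
Those of type (c2) contribute $O(X^2N^{4/3-2\alpha}c_N^2)$.

\emph{Case 3: \textup{(c3)} holds.} There are $O(1)$ such boxes. Relabel so that $K_1,K_2>0>K_3$, and let $f$ be the sum of the $u_K$ with $\lambda^{-5}\le K/N\le\lambda^5$. The contribution of the box is a quadrilinear expression in $(f,f,\bar f,\bar f)$. Near $(1,1,-1)$,
\[
\gamma=-\tfrac23\big[(\xi_1+\xi_3)p(\xi_1+\xi_3,\xi_2)+(\xi_2+\xi_3)p(\xi_2+\xi_3,\xi_1)+(\xi_1+\xi_2)p(\xi_1+\xi_2,\xi_3)\big].
\]
In the first two terms a derivative falls on a product of the form $f^y\overline{f^z}$. The third term is smooth. Together with the frequency cutoffs, it gives a symbol $iN^{1-\alpha}m(\xi/N)$ with $m\in C_c^\infty(\RR^4)$ real. Taking the real part of the expression replaces $m$ by
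\[
\tfrac12\big[m(\xi_1,\xi_2,\xi_3,\xi_4)-m(-\xi_3,-\xi_4,-\xi_1,-\xi_2)\big]=(\xi_1+\xi_3)m'+(\xi_2+\xi_4)m'',
\]
with $m',m''$ smooth. So this term has the same structure as the first two. By the definition of $X$ and~\eqref{eq:L46}, the contribution is at most
\[
N^{-\alpha}\sup_y\norm{D(f\overline{f^y})}_2\norm{f}_4^2\lesssim X^2N^{4/3-2\alpha}c_N^2 .
\]

The exponents $1-\frac{3\alpha}2$, $2-\frac{7\alpha}2$ and $\frac43-2\alpha$ are all smaller than $\frac{10}{21}$. This proves (d).
\end{proof}

\begin{lemma}\label{lem:bilinear}
If $\eps$ is small enough, then $X\lesssim1$.
\end{lemma}

\begin{proof}
Suppose that $\partial_t\rho_l=\partial_xj_l+\sigma_l$ for $l=1,2$. Let $\partial_x^{-1}$ be the multiplier $(ik)^{-1}\mathbf 1_{k\ne0}$, which maps $L^1(\TT)$ to $L^\infty(\TT)$. Then
\[
\frac d{dt}\int_\TT\rho_1\partial_x^{-1}\rho_2=\int_\TT\rho_1(j_2-\langle j_2\rangle)-j_1(\rho_2-\langle\rho_2\rangle)+\sigma_1\partial_x^{-1}\rho_2+\rho_1\partial_x^{-1}\sigma_2 .
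\]
With $\mu_l=\norm{\rho_l}_{L^\infty_tL^1_x}$, it follows that
\begin{equation}\label{eq:divcurl}
\Big|\int_I\int_\TT j_1\rho_2-\rho_1j_2\Big|\lesssim\mu_1\mu_2+\mu_1(\norm{j_2}_1+\norm{\sigma_2}_1)+\mu_2(\norm{j_1}_1+\norm{\sigma_1}_1).
\end{equation}

Define $J(f,g)=\sum_{k,l}\omega[k,l]\hat f(k)\overline{\hat g(l)}e^{i(k-l)x}$. Then $\rho(f,g)=\re(f\bar g)$ satisfies $\partial_t\rho=\partial_xj+\sigma$ with
\[
j(f,g)=\re J(f,g)-2U_N\rho(f,g),\qquad\sigma(f,g)=\re\big(L_Nf\cdot\bar g+L_Ng\cdot\bar f\big).
\]
If $f,g$ are among the functions $v_{N,a}$, Lemma~\ref{lem:normalform} gives
\begin{equation}\label{eq:densities}
\norm{\rho}_{L^\infty_tL^1_x}\lesssim c_N^2,\qquad\norm{j}_1+\norm{\sigma}_1\lesssim N^\alpha(1+N^{-\kappa}X^2)c_N^2 .
\end{equation}

Fix $10\le M\le N$ and $y\in\TT$. Put $F=D(u_N\overline{u_M^y})$ and $e=Nc_Nc_M$, and let
\[
v=v_{N,\chi},\qquad v'=Nv_{N,\xi\chi},\qquad w=v_{M,\chi}^y,\qquad w'=Mv_{M,\xi\chi}^y .
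\]
The linear parts of $v'$ and $w'$ are $Du_N$ and $Du_M^y$. The fluxes for $w,w'$ are formed with $U_M^y$ in place of $U_N$. By~\eqref{eq:divcurl} and~\eqref{eq:densities}, the quantity
\[
Z=\int_I\int_\TT\big[j(v',v)\rho(w,w)-\rho(v',v)j(w,w)\big]-\big[j(v,v)\rho(w',w)-\rho(v,v)j(w',w)\big]
\]
satisfies
\begin{equation}\label{eq:Zupper}
|Z|\lesssim N^{\alpha-1}(1+M^{-\kappa}X^2)e^2 .
\end{equation}

We now bound $Z$ from below. Let $G_1=v'\bar w-v\overline{w'}$ and $G_2=D(v\bar w)$. By Lemma~\ref{lem:normalform}(b),
\begin{equation}\label{eq:G}
\norm{G_1-F}_2+\norm{G_2-F}_2\lesssim XM^{-\kappa}e .
\end{equation}
The part of $Z$ that comes from the transport terms is
\[
-2\int_I\int_\TT(U_N-U_M^y)\re(G_1\bar vw).
\]
By Lemma~\ref{lem:normalform}(c) it is $O(N^{\alpha-1-\kappa}X^2e^2)$.

In the remaining part, let $\xi_1,\xi_2$ be the frequencies of the two factors of type $v$, and $\xi_3,\xi_4$ those of the two factors of type $w$. The factors with indices $2$ and $3$ are the conjugated ones, so $\xi_1-\xi_3=\xi_2-\xi_4$. Both brackets in $Z$ have the symbol
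\[
\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]=(\xi_2-\xi_4)g(\xi),\qquad
g(\xi)=\int_0^1\omega'\big[\tau\xi_1+(1-\tau)\xi_2,\ \tau\xi_3+(1-\tau)\xi_4\big]\,d\tau .
\]
This part of $Z$ is therefore
\[
2\pi\re\int_I\sum_{\xi_1-\xi_3=\xi_2-\xi_4}g(\xi)\Big(\widehat{v'}(\xi_1)\overline{\hat w(\xi_3)}-\hat v(\xi_1)\overline{\widehat{w'}(\xi_3)}\Big)(\xi_2-\xi_4)\overline{\hat v(\xi_2)}\hat w(\xi_4)\,dt .
\]
For $g\equiv1$ this expression would be $\re\iint G_1\overline{G_2}$.

For $\zeta\in[N/2,2N]$ and $\zeta'\in[M/2,2M]$ we have
\[
\big|\partial_\zeta^k\partial_{\zeta'}^l\,\omega'[\zeta,\zeta']\big|\le C_{k,l,\alpha}N^{\alpha-1-k}M^{-l}.
\]
This follows from homogeneity and smoothness if $M\ge N/8$, and from the explicit quotient otherwise. By concavity of $\omega'$, we also have $g_0:=\omega'[N,M]\ge\alpha N^{\alpha-1}$. In the variables $(\xi_{1,2}-N)/(\eps N)$ and $(\xi_{3,4}-M)/(\eps M)$, the function $g-g_0$ and its derivatives are thus $O_\alpha(\eps g_0)$ on $[-3,3]^4$. So $g-g_0$ has size at most $C_1\eps g_0$ on the frequencies that occur, where $C_1$ depends \emph{only on $\alpha$}. We require $C_1\eps\le\frac12$.

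Estimate~\eqref{eq:G} is uniform under translations. Remark~\ref{rem:translates} therefore gives
\[
Z\ge g_0\big(\norm{F}_2^2-\tfrac12Y_{N,M}^2e^2-CM^{-\kappa}X^2e^2\big).
\]
Combining this with~\eqref{eq:Zupper} and taking the supremum over $y$, we find
\[
Y_{N,M}^2\le C(1+M^{-\kappa}X^2)\qquad(10\le M\le N).
\]
On the other hand, \eqref{eq:envelope} gives $Y_{N,M}^2\le CM$ for all $M\le N$. Hence $X^2\le CM_0+CM_0^{-\kappa}X^2$ for every $M_0\ge10$, with $C$ independent of $M_0$. Since $X$ is finite, choosing $M_0$ large proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first keep the assumptions that $u$ is smooth on $[0,T]$ and that $s$ is an integer. Let
\[
\mathcal E=\Lambda_2(b_2)+\Lambda_3(b_3)+\Lambda_4(b_4),\qquad\Sigma=\sum_{H\in\cN}H^{2s-\kappa}c_H^2 .
\]
Here $\Lambda_2(b_2)=\norm{\partial_x^su}_{L^2}^2$. Splitting the sum at $H=A^{1/(s-\alpha/2)}$ gives
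\[
\Sigma\lesssim A^{2-\theta},\qquad\theta=\frac{\kappa}{s-\alpha/2}.
\]

For $n=3,4$, expand $\Lambda_n(b_n)$ over boxes and use Lemmas~\ref{lem:symbols}(b) and~\ref{lem:W}(c). Putting the two highest frequencies in $L^2$ and the others in $L^\infty$, we get at every time
\begin{equation}\label{eq:boundary}
|\Lambda_n(b_n)|\lesssim\sum_HH^{2s+(n-2)(1-3\alpha)/2}c_H^2\lesssim\Sigma .
\end{equation}
The same bound holds if one factor $u$ is replaced by $Ru$. For $n=2$, the term with $R$ in~\eqref{eq:Lambda} is zero. By the definition of $b_3$ and $b_4$, it follows that
\[
\frac{d\mathcal E}{dt}=i\Lambda_5(m_5)+O(\Sigma).
\]

We expand $\int_I\Lambda_5(m_5)\,dt$ over balanced quintuples. By Lemma~\ref{lem:bilinear} we may use Lemma~\ref{lem:products} with $X\lesssim1$. We claim that each quintuple contributes at most a constant times
\begin{equation}\label{eq:claim}
H^{2s+1-2\alpha}H^{\frac4{21}-\frac\alpha2}c_H^2=H^{2s-5\kappa/2}c_H^2 .
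\end{equation}

In case (d1), we use $\xi_1,\dots,\xi_4$ as coordinates on $\Gamma_5$. By Lemmas~\ref{lem:symbols}(c) and~\ref{lem:W}(c), $m_5$ has size $\lesssim H^{2s+1-2\alpha}(|K_3|/H)^{\alpha/2}$ on the box. This gives~\eqref{eq:claim}.

In case (d2), relabel the frequencies as $K_0,\dots,K_4$, with $K_0$ the lowest and $K_1,K_2>0>K_3,K_4$. Use $(\xi_0,\xi_1,\xi_3,\xi_4)$ as coordinates on $\Gamma_5$, and write
\[
m_5=\big(m_5-m_5|_{\xi_0=0}\big)+m_5|_{\xi_0=0}.
\]
The first term has size $\lesssim H^{2s+1-2\alpha}(|K_0|/H)^{\alpha/2}$, so (d2) gives~\eqref{eq:claim} for it. If $\eps$ is small, \eqref{eq:null5} applies to the second term after rescaling. That term is thus a sum of two symbols $(\xi_1+\xi_j)\tilde w_j$, $j=3,4$, with $\tilde w_j$ of size $\lesssim H^{2s-2\alpha}$. We estimate the differentiated product of $u_{K_1}$ and $u_{K_j}$ by the definition of $X$, and the other three factors by Lemma~\ref{lem:products}(b). The result is
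\[
H^{2s-2\alpha}\cdot Hc_H^2\cdot H^{3/7}c_H^2\le H^{2s+1-2\alpha}H^{\frac37-\alpha}c_H^2,
\]
which is again bounded by~\eqref{eq:claim}.

There are $O((1+\log H)^4)$ quintuples for each $H$. Hence $\mathcal E$ changes by $O(\Sigma)$ on any interval of length at most one. Adding these increments and using~\eqref{eq:boundary}, we obtain
\[
A^2\lesssim1+\norm{u_0}_{H^s}^2+(1+T)A^{2-\theta}.
\]
Young's inequality now gives $A\lesssim\norm{u_0}_{H^s}+(1+T)^{1/\theta}$, which is~\eqref{eq:growth}.

Now let $u$ be any solution as in the theorem, with $s$ an integer, and let $T<T^*$. By the local theory, $u$ is a limit of smooth solutions in $C([0,T];H^s)$, and their energy norms are eventually at most $E+1$. Therefore~\eqref{eq:growth} holds on $[0,T^*)$.

Finally, for real $s\ge2$ we apply this bound to the $H^2$ norm. It shows that $\norm{u_x}_{L^\infty}$ is bounded on bounded subintervals of $[0,T^*)$, so $T^*=\infty$. The last assertion of the theorem follows from Lemma~\ref{lem:energy}.
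\end{proof}

\end{document}
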